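# Persistent critical energies and failure of typical Hölder regularity for smooth cos-type quasiperiodic Schrödinger cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila proved that a typical analytic one-frequency Schrödinger operator has no critical energies and has Hölder continuous integrated density of states. We show that both statements fail for smooth potentials, at every Diophantine frequency. Every compact set in a fixed neighbourhood of zero in $C^\infty(\mathbb T)$ has a translate consisting entirely of cos-type potentials with a Cantor set of critical energies. At these energies the Lyapunov exponent is not Hölder continuous of any order. Hence neither acriticality nor Hölder continuity is prevalent in $C^\infty$. We also construct a Gevrey cos-type potential for which this behaviour persists on an interval of couplings and under all small analytic perturbations.

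## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. A potential $v:\mathbb T\to\mathbb R$, a frequency $\alpha$ and a phase $x$ define an operator on $\ell^2(\mathbb Z)$,
$$(H_{v,\alpha,x}\varphi)_n=\varphi_{n+1}+\varphi_{n-1}+v(x+n\alpha)\varphi_n .$$
Throughout, $\alpha$ is *Diophantine*: for some $\gamma>0$ and $\tau\ge1$,
$$\operatorname{dist}(j\alpha,\mathbb Z)\ge\gamma|j|^{-\tau}\qquad(j\neq0).$$
The eigenvalue equation generates the Schrödinger cocycle $(\alpha,A^{(E-v)})$, where
$$A^{(E-v)}(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.$$
Its Lyapunov exponent (LE) is
$$L(E)=\inf_{n\ge1}\frac1n\int_{\mathbb T}\log\|A^{(E-v)}(x+(n-1)\alpha)\cdots A^{(E-v)}(x)\|\,dx .$$
The density of states measure $\nu$ is the average over $x$ of the spectral measure of $\delta_0$. Its distribution function is the integrated density of states (IDS).

For analytic $v$, Hölder continuity of the LE and the IDS is known in two regimes. Goldstein and Schlag [GS] treated positive LE, under a strong Diophantine condition. Avila and Jitomirskaya [AJ] treated almost reducible cocycles. Avila's global theory shows that typically no third regime occurs. A measure-theoretically typical analytic potential has no critical energies [A1], and subcritical cocycles are almost reducible [A2] (see also [Ge]). This gives the *spectral dichotomy*: the spectrum splits into an almost reducible part and a part with uniformly positive LE. It also gives Hölder continuity of the IDS for typical operators [A2].

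Both regimes have smooth counterparts. Cai, Chavaudret, You and Zhou [CCYZ] proved $\frac12$-Hölder continuity for smooth almost reducible cocycles. Xu, Ge and Wang [XGW], building on Wang and Zhang [WZ], proved it for $C^2$ cos-type potentials at large coupling. This raises the question whether the two regimes exhaust the spectrum of a typical smooth potential. We show that they do not, even among cos-type potentials.

### 1.1. Main results

A function $v\in C^2(\mathbb T,\mathbb R)$ is of *cos-type* if it has exactly two critical points and both are non-degenerate.

**Definition 1.1.** A smooth cocycle $(\alpha,A)$ is *almost reducible* if there are smooth maps $B_n:\mathbb R/2\mathbb Z\to SL(2,\mathbb R)$ such that $B_n(\cdot+\alpha)^{-1}AB_n$ converges in $C^\infty$ to a constant. An energy $E$ is *critical* if $L(E)=0$ and $(\alpha,A^{(E-v)})$ is not almost reducible.

A critical energy lies in the spectrum. For analytic $v$ it is also critical in the sense of [A1], by [A2].

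**Definition 1.2** ([HSY]). A subset of $C^\infty(\mathbb T,\mathbb R)$ is *prevalent* if its complement lies in a Borel set all of whose translates are null for one compactly supported probability measure.

**Theorem 1.** *Let $\alpha$ be Diophantine. There is a neighbourhood $\mathcal U$ of $0$ in $C^\infty(\mathbb T,\mathbb R)$ with the following property. For every compact $\mathcal K\subset\mathcal U$ there is $v\in C^\infty(\mathbb T,\mathbb R)$ such that, for **every** $w\in\mathcal K$, the potential $v+w$ is of cos-type and has a Cantor set of energies $E$ satisfying:*

1. *$E$ is critical;*
2. *$\displaystyle\limsup_{E'\to E}\frac{|L(E')-L(E)|}{|E'-E|^{\rho}}=\infty$ for every $\rho>0$;*
3. *$\displaystyle\lim_{\epsilon\to0}\frac{\log\nu([E-\epsilon,E+\epsilon])}{\log\epsilon}=0$.*

**Corollary 2.** *For every Diophantine $\alpha$, none of the following properties is prevalent in $C^\infty(\mathbb T,\mathbb R)$: absence of critical energies, the spectral dichotomy, Hölder continuity of the LE, Hölder continuity of the IDS.*

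For analytic perturbations a single Gevrey potential suffices, and the loss of regularity is more severe. We write $v\in G^s$ if $|\hat v(j)|\le Ce^{-c|j|^{1/s}}$ for some $C,c>0$. We write $|w|_h$ for the supremum of $|w|$ on $|\operatorname{Im}x|<h$.

**Theorem 3.** *Let $\alpha$ be Diophantine. There are $s$ and $A$, depending only on $\tau$, and a potential $v\in G^s$ with the following property. For every $h>0$ there is $\delta>0$ such that the conclusions of Theorem 1 hold for $\lambda v+w$ whenever $1\le\lambda\le1+\delta$ and $w$ is real analytic with $|w|_h\le\delta$. Moreover, for each $E$ in the Cantor set and all small $\epsilon>0$,*
$$\nu([E-\epsilon,E+\epsilon])\ge|\log\epsilon|^{-A},\qquad\sup_{|E'-E|\le\epsilon}|L(E')-L(E)|\ge|\log\epsilon|^{-A}.$$

**Remark (a).** Let $v$ be as in Theorem 3. The LE of $\lambda v$ is $\frac12$-Hölder for small $\lambda$ by [CCYZ] and for large $\lambda$ by [XGW]. On a whole interval of intermediate couplings it is not Hölder. So the large coupling hypothesis of [XGW] cannot be replaced by the exclusion of a null set of couplings.

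**Remark (b).** We make no claim about singular continuous spectrum, or about a singular part of $\nu$. Whether these are absent for prevalent smooth potentials is not decided here. The index $s$ in Theorem 3 is far from optimal.

### 1.2. Remarks on earlier counterexamples

Individual examples of irregular behaviour are known. The critical almost Mathieu operator has critical energies, and Bourgain [Bo] observed that its LE need not be Hölder even for Diophantine frequencies. Any small change of the coupling destroys this example.

Wang and You [WY] showed that the LE can be discontinuous in the $C^\infty$ topology on cocycles. Gevrey versions were obtained in [GWYZ, LTY], while continuity holds for Gevrey index below $2$ [CGYZ]. The closest result to ours is due to Xu and Zhang [XZ]. For each large coupling they construct a Gevrey potential whose LE is discontinuous in the energy.

These constructions work at positive LE and tune the cocycle to an exact resonance at infinitely many scales. They do not address persistence under perturbation, so they leave room for a smooth version of Avila's theorem. Our mechanism works at zero LE and needs no exact tuning of the potential.

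### 1.3. The idea for the proof

Suppose that at some energy the cocycle is conjugate to a parabolic constant. Long waves then behave like a free particle with some effective mass $\Lambda$, and they feel potentials of size $\Lambda^{-1}$.

We add a barrier depending only on $y=mx$, where $m\alpha$ is close to an integer. After averaging over $x$, the cocycle becomes a periodic differential equation in $y$. Tunnelling makes its bands thin, so at a band edge we obtain a new parabolic constant with a much larger mass. The next barrier can therefore be much lower. If the masses grow faster than every power of the frequencies $m$, the barriers sum to a smooth function.

This recursion is very unstable, since the new mass depends exponentially on the old one, and the old one depends on the unknown perturbation $w$. The main point is that *the energy can correct the error*. One barrier creates many bands with a wide range of masses. Whatever the old mass is within a given window, at least two band edges have mass in the next prescribed window. So the barriers are chosen once for all $w\in\mathcal K$, and only the energy depends on $w$.

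This covering argument is in the spirit of the blenders of Bonatti and Díaz [BD] and of Berger's work on families [Be]. The averaging follows Neishtadt's method [N]. Thin bands caused by tunnelling are familiar for adiabatic quasiperiodic operators; see Fedotov and Klopp [FK]. Defining a potential through a prescribed positive solution, as in Section 3, is a device used by Bjerklöv [Bj].

Section 2 collects basic lemmas, and Section 3 constructs the initial potential. Section 4 derives the main theorems from a key lemma, which is proved in Sections 5 and 6. The averaging lemma is proved in the Appendix.

### 1.4. Definitions and notations

Fix
$$a=1000\tau,\qquad b=a\tau+1,\qquad\text{and an integer }p\ge5b(\tau+2)+1 .$$
Unless stated otherwise, the constants $C,c>0$ and the meaning of "$Q$ is large" depend only on $\alpha,\gamma,\tau$. For functions of two variables, $|\cdot|_h$ refers to the product of two strips. The mean over $x\in\mathbb T$ is denoted by $\langle\cdot\rangle$.

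Put
$$N_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad N_-=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad P=I+N_+,\quad M_g=\begin{pmatrix}1+g&1\\g&1\end{pmatrix}.$$
In the coordinates $(\varphi_n,\varphi_n-\varphi_{n-1})$, the matrix $A^{(E-v)}$ becomes $M_g$ with $g=E-2-v$. Note that
$$M_{g+f}=M_g(I+fN_-).\tag{1.1}$$

**Definition 1.3.** Let $Q,\Lambda\ge1$. A real analytic function $g$ is *$(Q,\Lambda)$-parabolic* if there is $B=(B_{ij}):\mathbb T\to SL(2,\mathbb R)$ such that $g$ and $B$ are holomorphic on $|\operatorname{Im}x|<Q^{-2}$ and

- **(P1)** $|B(\cdot+\alpha)^{-1}M_gB-P|_{Q^{-2}}\le Q^{-3b}\Lambda^{-1}$;
- **(P2)** $|B|_{Q^{-2}}^2\le Q^3\Lambda$;
- **(P3)** $\langle B_{11}^2\rangle\ge\Lambda$ and $\sup_{\mathbb T}B_{11}^2\le Q\Lambda$.

We call $B$ a *frame* for $g$.

**Notation (the next scale).** Given a large $Q$, Dirichlet's theorem provides an integer $m$ with $0<|m|\le Q^a$ and $m\alpha\equiv\hbar\pmod 1$, where $0<\hbar\le Q^{-a}$. Fix such an $m$ and put $Q'=1/\hbar$. The Diophantine condition gives
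$$Q^a\le Q'\le Q^b,\qquad Q^3\le|m|\le Q'.\tag{1.2}$$

## 2. Preliminaries

### 2.1. Two facts on the Lyapunov exponent

We use the following special case of [CCYZ, Theorem 1.1].

**Theorem 4.** *If $\alpha$ is Diophantine and the smooth cocycle $(\alpha,A^{(E-v)})$ is almost reducible, then there is a constant $C$ such that $|L(E')-L(E)|\le C|E'-E|^{1/2}$ for $E'$ near $E$.*

We also use the Thouless formula $L(z)=\int\log|z-s|\,d\nu(s)$, valid for all $z\in\mathbb C$ [CS].

**Lemma 5.** *If $L(E)=0$, then for $0<\epsilon<1$, with $C$ depending on $v$,*
$$\sup_{|E'-E|\le\epsilon}L(E')\ge\tfrac13\,\nu([E-\epsilon^2,E+\epsilon^2])-C\epsilon .$$

*Proof.* By the Thouless formula,
$$L(E+i\epsilon^2)=\frac12\int\log\Big(1+\frac{\epsilon^4}{(E-s)^2}\Big)d\nu(s)\ge\tfrac13\,\nu([E-\epsilon^2,E+\epsilon^2]).$$
The same formula shows that $L(E+i\epsilon^2)$ is the Poisson integral of $L|_{\mathbb R}$. The part of this integral with $|E'-E|>\epsilon$ is at most $\int_{|s|>\epsilon}\epsilon^2s^{-2}\log(C+|s|)\,ds\le C\epsilon$. ∎

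### 2.2. Averaging

If $R$ is real analytic, Fourier series give a real analytic solution of $X(x+\alpha)-X(x)=R(x)-\langle R\rangle$ with $\langle X\rangle=0$ and
$$|X|_{h-\delta}\le C\delta^{-\tau-1}|R|_h\qquad(0<\delta<h\le1).\tag{2.1}$$

For $G:\mathbb T\to sl(2,\mathbb R)$, let $\Phi_G(y)$ be the value at $t=\hbar$ of the solution of $\partial_tY=G(y+t)Y$, $Y(0)=I$. Let $R^\circ$ denote the traceless part of a $2\times2$ matrix $R$. Note that $\|R^\circ\|\le\|R\|$.

**Lemma 6.** *There is $C_1=C_1(\gamma,\tau)$ with the following property. Let $0<\sigma\le1$, $\Gamma\ge1$, $\hbar>0$ and an integer $r\ge1$ satisfy*
$$\theta:=C_1\hbar\,\Gamma\,(r/\sigma)^{2\tau+2}\le\tfrac14 .$$
*Let $\mathcal A:\mathbb T^2\to SL(2,\mathbb R)$ be real analytic with $|\mathcal A-I|_\sigma\le\hbar\Gamma$. Then there are real analytic maps $Z:\mathbb T^2\to SL(2,\mathbb R)$ and $G:\mathbb T\to sl(2,\mathbb R)$ such that*
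$$|Z-I|_{\sigma/2}\le\theta,\qquad|G-\hbar^{-1}\langle\mathcal A^\circ\rangle|_{\sigma/2}\le2\theta\Gamma,$$
$$|Z(x+\alpha,y+\hbar)^{-1}\mathcal A(x,y)Z(x,y)-\Phi_G(y)|_{\sigma/2}\le\theta^r .$$
*The map $G$ depends continuously on $\mathcal A$ in these norms.*

The proof is in the Appendix.

## 3. A cos-type potential with large effective mass

For small $\eta>0$ put
$$\phi(x)=(\sin^2\pi x+\eta)^p,\qquad v_*(x)=-\frac{\phi(x+\alpha)+\phi(x-\alpha)}{\phi(x)},\qquad Q_0=\eta^{-\tau-2}.$$

**Lemma 7.** *For all sufficiently small $\eta$:*

1. *every real function within distance $\eta$ of $v_*$ in $C^2$ is of cos-type;*
2. *$|v_*|_\eta<\infty$, and $g_0=-2-v_*$ is $(Q_0,\Lambda_0)$-parabolic for some $\Lambda_0\in[Q_0^{5b},Q_0^p]$.*

*Proof.* (1) Write $f=-v_*=n/\phi$. The numerator $n$ is even, bounded below by $c$, and bounded in $C^2$, uniformly in $\eta$. We have
$$\frac{f'}{f}=\frac{n'}{n}-\frac{p\pi\sin2\pi x}{\sin^2\pi x+\eta},\qquad\Big|\frac{n'}{n}\Big|\le C|x| .$$
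Hence there is $\delta>0$, independent of small $\eta$, such that $f\ge1$ and $f'(x)/x\le-1$ for $0<|x|\le\delta$. For $|x|\le2\eta$ we have $f'/f=O(1)$ and $(f'/f)'\le-c/\eta$, so $f''\le-1$ there. Thus every $\eta$-perturbation of $f$ has exactly one critical point in $[-\delta,\delta]$, and it is non-degenerate.

Outside $(-\delta,\delta)$, as $\eta\to0$, the function $f$ converges in $C^2$ to
$$(\cos\pi\alpha+\sin\pi\alpha\cot\pi x)^{2p}+(\cos\pi\alpha-\sin\pi\alpha\cot\pi x)^{2p}.$$
This is a polynomial in $\cot^2\pi x$ with positive coefficients. Its only critical point is $x=\frac12$, which is non-degenerate. This proves (1).

(2) Let $q(x)=1/(\phi(x)\phi(x+\alpha))$ and solve $X(x+\alpha)-X(x)=q(x)-\langle q\rangle$. Put
$$B=\begin{pmatrix}\phi&0\\\phi-\phi(\cdot-\alpha)&1/\phi\end{pmatrix}\begin{pmatrix}1&X\\0&1\end{pmatrix}\begin{pmatrix}\langle q\rangle^{1/2}&0\\0&\langle q\rangle^{-1/2}\end{pmatrix}.$$
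The first factor conjugates $M_{g_0}$ to $I+qN_+$. Therefore $B(\cdot+\alpha)^{-1}M_{g_0}B=P$.

For $|\operatorname{Im}x|<\eta$ we have $\operatorname{Re}(\sin^2\pi x+\eta)\ge\sin^2(\pi\operatorname{Re}x)+\eta/2$. The points $x$ and $x+\alpha$ cannot both be near $0$. Hence $|1/\phi|_\eta+|q|_\eta\le C\eta^{-p}$, and $|X|_{\eta/2}\le C\eta^{-p-\tau-1}$ by (2.1). Integrating over $|x|\le\sqrt\eta$ gives $\langle q\rangle\ge c\eta^{-p+1/2}$. It follows that $|B|_{\eta/2}^2\le C\eta^{-2\tau-3}\langle q\rangle$.

Set $\Lambda_0=\langle B_{11}^2\rangle=\langle q\rangle\langle\phi^2\rangle$. This number is comparable to $\langle q\rangle$ and to $\sup B_{11}^2$. For small $\eta$ we obtain (P1)–(P3), and
$$Q_0^{5b}\le\eta^{-p+1}\le\Lambda_0\le C\eta^{-p}\le Q_0^p .\qquad∎$$

From now on $\eta$ is fixed, so small that Lemma 7 holds and $Q_0$ is large.

## 4. The proof of the main theorems based on an inductive step (Lemma 8)

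### 4.1. The inductive step

The order of the quantifiers in the next lemma is essential: $U$ does not depend on $g$, $f$ or $\lambda$.

**Lemma 8.** *Let $Q$ be large, let $m$ and $Q'$ be as in (1.2), and let $\Lambda\ge1$ and $Q'\Lambda\le\Lambda'\le e^Q$. There are a point $y_*\in\mathbb T$ and a real trigonometric polynomial $U$ with*
$$\deg U\le Q'^2,\qquad\|U\|_{C^0}\le Q'^{-3/2}\Lambda^{-1},$$
*such that the following holds. Let $g$ be $(Q,\Lambda)$-parabolic, let $f$ be real analytic with $|f|_{Q^{-2}}\le Q^{-4b}\Lambda^{-1}$, and let $\lambda\in[1,2]$. Then there are real numbers $t^0,t^1$ with*
$$|t^i|\le Q'^{-3/2}\Lambda^{-1},\qquad|t^0-t^1|\ge Q'^{-3}\Lambda^{-1},$$
*such that each function $g+f+\lambda U+t^i$ is $(Q',\Lambda')$-parabolic, with a frame $B'$ satisfying*
$$\|B'(x)e_1\|^2\le Q'\Lambda\quad\text{whenever }\operatorname{dist}(mx-y_*,\mathbb Z)\le1/Q'.\tag{4.1}$$

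### 4.2. The iteration

Put $Q_{n+1}=Q_n'$. Call a sequence $(\Lambda_n)$, starting with the $\Lambda_0$ of Lemma 7, *admissible* if
$$\Lambda_n\ge Q_n^{5b},\qquad Q_{n+1}\Lambda_n\le\Lambda_{n+1}\le e^{Q_n}\qquad(n\ge0).$$
For such a sequence, let $U_{n+1}$ be given by Lemma 8 for $(Q_n,\Lambda_n,\Lambda_{n+1})$, and put
$$u=-\sum_{n\ge1}U_n .$$
For a real function $w$, put $T_0(w)=\sum_j|\hat w(j)|$ and $T_n(w)=\sum_{|j|>Q_{n-1}}|\hat w(j)|$ for $n\ge1$. Call $w$ *compatible* if
$$T_n(w)\le\tfrac12Q_n^{-4b}\Lambda_n^{-1}\qquad(n\ge0).$$

**Proposition 9.** *Let $(\Lambda_n)$ be admissible, let $w$ be compatible, and let $\lambda\in[1,2]$. Then $v_*+\lambda u+w$ is of cos-type. It has a Cantor set of energies $E$ such that $L(E)=0$ and, for all $n\ge1$,*
$$\nu([E-\epsilon_n,E+\epsilon_n])\ge Q_n^{-3},\qquad\text{where }\epsilon_n=Q_n(\Lambda_{n-1}/\Lambda_n)^{1/2}.\tag{4.2}$$

*Proof.* Let $w_0=0$, and for $n\ge1$ let $w_n$ be the Fourier truncation of $w$ to $|j|\le Q_{n-1}$. Then $f_n=w_n-w_{n+1}$ has degree at most $Q_n$, so
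$$|f_n|_{Q_n^{-2}}\le2T_n(w)\le Q_n^{-4b}\Lambda_n^{-1}.$$
By Bernstein's inequality, $f_n$ and $U_{n+1}$ have $C^2$ norm at most $Q_n^{-b}$. Hence $\|\lambda u+w\|_{C^2}\le\eta$, and the potential is of cos-type.

**The energies.** Starting from $g_0$, Lemma 8 produces $(Q_n,\Lambda_n)$-parabolic functions $g_n$ with frames $B_n$, where
$$g_{n+1}=g_n+f_n+\lambda U_{n+1}+t_{n+1}.$$
There are two choices of $t_{n+1}$ at each step. Put $E=\sum_{n\ge1}t_n$. Then $g_n$ converges to $g=E-2-(v_*+\lambda u+w)$, and
$$\|g-g_n\|_{C^0}\le T_n(w)+3\sum_{j>n}Q_j^{-3/2}\Lambda_{j-1}^{-1}\le Q_{n+1}^{-1}\Lambda_n^{-1}.\tag{4.3}$$
If two sequences of choices first differ at $t_{n+1}$, the distance between their energies lies between $\frac12Q_{n+1}^{-3}\Lambda_n^{-1}$ and $Q_{n+1}^{-1}$. So these energies form a homeomorphic image of $\{0,1\}^{\mathbb N}$.

**Vanishing of the LE.** By (1.1), (P1), (P2) and (4.3),
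$$\|B_n(\cdot+\alpha)^{-1}M_gB_n-P\|_{C^0}\le Q_n^{-3b}+CQ_n^3/Q_{n+1}\longrightarrow0 .$$
The LE is invariant under conjugacy. Hence $L(E)\le j^{-1}\log\|P^j\|$ for every $j\ge1$, and $L(E)=0$.

**Proof of (4.2).** Write $B_ne_1=(\psi,\psi^*)^T$. By (P1)–(P3) and (4.3),
$$\|M_g(x)B_n(x)e_1-B_n(x+\alpha)e_1\|\le2 .$$
Subtracting the two components gives $|\psi^*(x)-\psi(x)+\psi(x-\alpha)|\le4$. Inserting this in the first component gives
$$|\psi(x+\alpha)+\psi(x-\alpha)-(2+g(x))\psi(x)|\le6 .\tag{4.4}$$

Fix $x$ and put $\psi_j=\psi(x+j\alpha)$. Let $m$ and $y_*$ come from the step that produced $B_n$. The point $m(x+j\alpha)$ advances by $1/Q_n$ modulo $1$ when $j$ increases by one. So there are integers $-2Q_n\le j_-\le0<j_+\le2Q_n$ at which (4.1) applies. At these integers,
$$|\psi_{j_\pm}|+|\psi_{j_\pm-1}|\le C(Q_n\Lambda_{n-1})^{1/2}.$$
Let $\varphi_j=\psi_j$ for $j_-\le j<j_+$ and $\varphi_j=0$ otherwise. Let $H_x$ be the operator with phase $x$. Together with (4.4), the last bound gives
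$$\|(H_x-E)\varphi\|\le C(Q_n\Lambda_{n-1})^{1/2}.$$

By (P3), the set $\Omega=\{x:\psi(x)^2\ge\Lambda_n/2\}$ has measure at least $1/(2Q_n)$. For $x\in\Omega$ we have $\|\varphi\|^2\ge\Lambda_n/2$, so $\|(H_x-E)\varphi\|\le\frac12\epsilon_n\|\varphi\|$. Let $\Pi_x$ be the spectral projection of $H_x$ for $[E-\epsilon_n,E+\epsilon_n]$. Then $\|\Pi_x\varphi\|^2\ge\frac34\|\varphi\|^2$, and by the Cauchy–Schwarz inequality
$$\sum_{|j|\le2Q_n}\|\Pi_x\delta_j\|^2\ge\tfrac34\qquad(x\in\Omega).$$
Integrating over $x$ yields $5Q_n\,\nu([E-\epsilon_n,E+\epsilon_n])\ge3/(8Q_n)$, which implies (4.2). ∎

In both applications below $\epsilon_n\to0$. For small $\epsilon$, let $n=n(\epsilon)$ be the largest index with $\epsilon_n>\epsilon$. Then (4.2) at index $n+1$ gives
$$\nu([E-\epsilon,E+\epsilon])\ge Q_n^{-3b},\qquad|\log\epsilon|\ge|\log\epsilon_n| .\tag{4.5}$$

### 4.3. The proof of Theorem 1

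Let
$$\mathcal U=\Big\{w\in C^\infty(\mathbb T,\mathbb R):\ \sum_j(1+|j|)^{b(4b+p)}|\hat w(j)|<\tfrac12Q_0^{-4b-p}\Big\}.$$
Since $Q_n\le Q_{n-1}^b$, every $w\in\mathcal U$ satisfies $T_n(w)\le\frac12Q_n^{-4b-p}$ for all $n\ge0$.

Let $\mathcal K\subset\mathcal U$ be compact. For $n\ge1$ let $K_n^*$ be the largest integer $K\le p+n$ such that
$$\sup_{w\in\mathcal K}T_n(w)\le\tfrac12Q_n^{-4b-K}.$$
Then $K_n^*\ge p$. Also $K_n^*\to\infty$, because $\mathcal K$ is bounded in every $C^k$. Put
$$K_n=\min_{j\ge n}K_j^*,\qquad\Lambda_n=Q_n^{K_n}\qquad(n\ge1).$$
The sequence $K_n$ is nondecreasing and tends to infinity. For $n\ge1$ we have
$$\Lambda_{n-1}\le Q_{n-1}^{K_n}\le Q_n^{K_n/2},\qquad\Lambda_n\le Q_{n-1}^{b(p+n)}\le e^{Q_{n-1}}.$$
So $(\Lambda_n)$ is admissible, and every $w\in\mathcal K$ is compatible.

For each $k$ and $n\ge1$, Bernstein's inequality gives $\|U_{n+1}\|_{C^k}\le(2\pi)^kQ_n^{2bk-K_n}$, which is summable in $n$. Thus $v=v_*+u$ is smooth.

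Apply Proposition 9 with $\lambda=1$. Since $\epsilon_n\le Q_n^{1-K_n/4}$, (4.5) gives conclusion (3). Lemma 5 then gives (2). By Theorem 4 the cocycle at $E$ is not almost reducible. Since $L(E)=0$, this proves (1). ∎

### 4.4. The proof of Corollary 2

Let $\mathbb P$ be a Borel probability measure on the Polish space $C^\infty(\mathbb T,\mathbb R)$. Countably many translates of $\mathcal U$ cover the space. By inner regularity there are $w_0$ and a compact $\mathcal K\subset\mathcal U$ with $\mathbb P(w_0+\mathcal K)>0$. Take $v$ from Theorem 1. All four properties fail on $v+\mathcal K$, and this set has a translate of positive measure. ∎

### 4.5. The proof of Theorem 3

Take $\Lambda_n=\exp(Q_{n-1}^{1/2})$ for $n\ge1$. This sequence is admissible by (1.2). For $n\ge1$, the polynomial $U_{n+1}$ has degree at most $Q_{n-1}^{2b^2}$ and size at most $Q_{n+1}^{-1}\exp(-Q_{n-1}^{1/2})$. Therefore $v=v_*+u$ belongs to $G^s$ with $s=4b^2$.

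We may assume $h\le\eta$ and $\delta\le1$. Write $\lambda v+w=v_*+\lambda u+\tilde w$, where $\tilde w=w+(\lambda-1)v_*$. With a constant $C_h$ independent of $n$ and $\delta$,
$$T_0(\tilde w)\le C_h\delta,\qquad T_n(\tilde w)\le C_h\delta\,e^{-2\pi hQ_{n-1}}\quad(n\ge1).$$
So $\tilde w$ is compatible when $\delta$ is small, and Proposition 9 applies.

For large $n$ we have $\epsilon_n\le\exp(-Q_{n-1}^{1/3})$. Then (4.5) gives
$$\nu([E-\epsilon,E+\epsilon])\ge Q_{n-1}^{-3b^2}\ge|\log\epsilon|^{-9b^2}.$$
With Lemma 5 this proves both inequalities for $A=10b^2$. Conclusions (1)–(3) follow as in Section 4.3. ∎

## 5. Some preparation for the proof of Lemma 8

We study perturbations of a periodic square barrier. Let $Q$ be large and $10\le S\le2Q$. Put
$$\ell=Q^{-2},\qquad J=[1-\ell,1],\qquad y_*=1-\ell/2,\qquad\mu_0=4(S+1)^2\ell^{-2}\le Q^7 .$$
Let $\chi$ be the indicator function of $J+\mathbb Z$. Fix any $\mu\in[\mu_0,Q^2\mu_0]$. For $\kappa\in[S/\ell,(S+1)/\ell]$ put
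$$k=\sqrt{\mu-\kappa^2},\qquad G_\kappa^0(y)=\begin{pmatrix}0&1\\\mu\chi(y)-k^2&0\end{pmatrix}.$$
Then $Q^2\le\kappa\le k\le Q^5$. As $\kappa$ runs through its interval, $k$ runs monotonically through an interval of length at least
$$\frac{(2S+1)\ell^{-2}}{2\sqrt\mu}\ge\frac Q4 .\tag{5.1}$$

**Lemma 10.** *Let $G_\kappa:\mathbb T\to sl(2,\mathbb R)$ be jointly continuous in $(\kappa,y)$, with $\int_0^1\|G_\kappa-G_\kappa^0\|\,dy\le Q^{-50}$. There are two values of $\kappa$, whose values of $k$ differ by at least $1$, with the following property. The equation*
$$\partial_y\Psi=G_\kappa\Psi-\Psi N_+\tag{5.2}$$
*has a $1$-periodic solution $\Psi:\mathbb R\to SL(2,\mathbb R)$, with first column $\psi=(\psi_1,\psi_2)^T$, such that*
$$\sup\|\Psi\|\le Q^{13}e^{S/2},\qquad\int_0^1\psi_1^2\,dy\ge Q^{-6}e^S,\qquad\|\psi(y_*)\|\le Q^{12}.\tag{5.3}$$

*Proof.* **Step 1: comparison with the model.** Conjugate both systems by $\Delta=\operatorname{diag}(k^{-1/2},k^{1/2})$. The model generator becomes
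$$\begin{pmatrix}0&k\\-k&0\end{pmatrix}\ \text{ on }[0,1-\ell],\qquad\begin{pmatrix}0&k\\\kappa^2/k&0\end{pmatrix}\ \text{ on }J.$$
The perturbation $R=\Delta^{-1}(G_\kappa-G_\kappa^0)\Delta$ satisfies $\int_0^1\|R\|\le Q^{-45}$.

The first generator produces rotations. The second has eigenvalues $\pm\kappa$ and is diagonalized by
$$W=\begin{pmatrix}1&1\\\kappa/k&-\kappa/k\end{pmatrix},\qquad\|W\|=\sqrt2,\qquad\|W\|\,\|W^{-1}\|=k/\kappa\le Q^5 .$$
So the model propagator from $s$ to $y$, for $0\le s\le y\le1$, has norm at most $Q^5e^{\kappa|[s,y]\cap J|}$. Let $Y$ and $Y^0$ be the fundamental matrices of the perturbed and model systems, equal to $I$ at $0$. Duhamel's formula gives, for $0\le y\le1$,
$$\|Y(y)\|\le2Q^5e^{\kappa|[0,y]\cap J|},\qquad\|Y(y)-Y^0(y)\|\le2Q^{-35}e^{\kappa|[0,y]\cap J|}.\tag{5.4}$$

**Step 2: band edges.** For a real matrix $T$ put $z(T)=T_{11}+T_{22}+i(T_{12}-T_{21})$. This number is unchanged when $T$ is conjugated by a rotation. Direct multiplication gives
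$$z(Y^0(1))=\Big(2\cosh\kappa\ell+i\Big(\frac k\kappa-\frac\kappa k\Big)\sinh\kappa\ell\Big)e^{ik(1-\ell)}.$$
The first factor has real part at least $e^{\kappa\ell}$. Let $T=Y(1)$. By (5.4), $|z(T)-z(Y^0(1))|\le\frac12e^{\kappa\ell}$, and
$$\tfrac12e^S\le|z(T)|\le Q^6e^S .$$
Moreover $z(T)$ has an argument, continuous in $\kappa$, which differs from $k(1-\ell)$ by less than $\pi$.

Take a parameter interval on which $k(1-\ell)$ varies by $5\pi$. It contains a subinterval on which this argument stays in some $[2\pi n,2\pi n+\pi/2]$ and passes from one endpoint to the other. There $\operatorname{tr}T=\operatorname{Re}z(T)$ passes from a value above $2$ to $0$. So for some $\kappa$,
$$\operatorname{tr}T=2,\qquad\zeta:=\operatorname{Im}z(T)\in[\tfrac14e^S,\,Q^6e^S].$$
By (5.1) there are two such parameters whose values of $k$ differ by at least $1$. Fix either one.

Choose a rotation $O$ whose first column is fixed by $T$. Then $O^{-1}TO=I+\zeta N_+$. With $O_\zeta=O\operatorname{diag}(\zeta^{1/2},\zeta^{-1/2})$ we get $TO_\zeta=O_\zeta P$. Hence
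$$\Psi(y)=\Delta\,Y(y)\,O_\zeta\,(I-yN_+)$$
is $1$-periodic and solves (5.2). Its first column is $\psi=\zeta^{1/2}\Delta X$, where $X(y)=Y(y)Oe_1$ is periodic.

**Step 3: the periodic solution.** On $[0,1-\ell]$, by (5.4), $X$ is within $2Q^{-35}$ of a unit vector rotating with speed $k$. Thus $\|X\|\le2$ there, and $\int_0^{1-\ell}X_1^2\ge\frac14$. This gives
$$\int_0^1\psi_1^2\ge\frac{\zeta}{4k}\ge Q^{-6}e^S .$$

On $J$ write $X=W\xi$ with $\xi=(\xi_+,\xi_-)^T$. Then
$$|\partial_y\xi_\pm\mp\kappa\xi_\pm|\le Q^5\|R\|\,\|\xi\| .$$
Since $X(1)=X(0)$, we have $\|\xi\|\le2Q^5$ at both ends of $J$. Put $\omega(y)=e^{-\kappa\operatorname{dist}(y,\partial J)}$ and $\Xi=\sup_J\|\xi\|/\omega$. Integrate the equation for $\xi_+$ from the right end of $J$, and that for $\xi_-$ from the left end. Since $e^{-\kappa|s-y|}\omega(s)\le\omega(y)$, we obtain
$$|\xi_\pm(y)|\le\omega(y)\,(2Q^5+Q^{-40}\Xi).$$
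Hence $\Xi\le5Q^5$, and $\|X\|\le Q^6\omega$ on $J$.

It follows that $\|\psi\|\le Q^{12}e^{S/2}$ everywhere. Since $\omega(y_*)\le e^{-S/2}$, also $\|\psi(y_*)\|\le Q^{12}$. The second column of $\Psi$ is $\zeta^{-1/2}\Delta YOe_2-y\psi$, so (5.4) gives the first bound in (5.3). ∎

## 6. The proof of Lemma 8

### 6.1. The barrier

Define $S$ by
$$e^S=Q'^{1/2}\Lambda'/\Lambda .$$
Then $10\le S\le2Q$. Let $\ell,y_*,\mu_0,\chi$ be as in Section 5, and put $\sigma=Q^{-60}$. Let $V$ be the Fejér mean of $\chi$ of degree $d=\lfloor Q^{60}\rfloor$. The standard estimates for the Fejér kernel, and Bernstein's inequality, give
$$0\le V\le1,\qquad\|V-\chi\|_{L^1}\le Cd^{-1}\log d,\qquad|V|_\sigma\le e^{2\pi}.$$
Define
$$U(x)=\hbar^2\mu_0\Lambda^{-1}V(mx).$$
This polynomial has the required degree and size by (1.2).

Now let $g,f,\lambda$ be given, and let $B$ be a frame for $g$. Put
$$\beta=\langle B_{11}^2\rangle\in[\Lambda,Q\Lambda],\qquad\mu=\lambda\mu_0\beta/\Lambda\in[\mu_0,Q^2\mu_0].$$
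For $\kappa$ and $k$ as in Section 5, put $t=-\hbar^2k^2/\beta$ and $g'=g+f+\lambda U+t$. Then $|t|\le Q'^{-3/2}\Lambda^{-1}$, and
$$\lambda U(x)+t=\hbar^2\beta^{-1}F(mx),\qquad\text{where }F=\mu V-k^2,\quad|F|_\sigma\le Q^{10}.$$

### 6.2. Reduction to a periodic equation

Let $D=\operatorname{diag}(\hbar^{-1/2},\hbar^{1/2})$. Treating $x$ and $y$ as independent variables, put
$$\mathcal A(x,y)=D^{-1}B(x+\alpha)^{-1}M_g(x)\Big(I+\big(f(x)+\hbar^2\beta^{-1}F(y)\big)N_-\Big)B(x)D .$$
By (1.1), $\mathcal A(x,mx)$ is the conjugate of $M_{g'}$ by $BD$.

The matrix $\mathcal N=B^{-1}N_-B$ has lower left entry $B_{11}^2$, and $|\mathcal N|_\sigma\le Q^3\Lambda$. Both the error in (P1) and $f\mathcal N$ are bounded by $Q^{-3b}\le\hbar^3$. Hence, in the norm $|\cdot|_\sigma$,
$$D\mathcal AD^{-1}=P+\hbar^2\beta^{-1}F\,P\mathcal N+O(\hbar^3).$$
The map $R\mapsto D^{-1}RD$ multiplies the upper right entry by $\hbar$ and the lower left entry by $\hbar^{-1}$. Therefore
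$$\mathcal A(x,y)=I+\hbar\begin{pmatrix}0&1\\F(y)B_{11}^2(x)/\beta&0\end{pmatrix}+O(\hbar^2Q^{13}).$$

Apply Lemma 6 with $\Gamma=Q^{14}$ and $r=\lceil Q^2\rceil$. Since $\hbar\le Q^{-1000\tau}$, we have $\theta\le\hbar Q^{263\tau}\le\hbar^{1/2}$. We obtain $Z$ and $G=G_\kappa$ such that, in the norm $|\cdot|_{\sigma/2}$,
$$|Z-I|\le\hbar^{1/2},\qquad\Big|G-\begin{pmatrix}0&1\\F&0\end{pmatrix}\Big|\le Q^{-400},\tag{6.1}$$
$$|Z(x+\alpha,y+\hbar)^{-1}\mathcal A(x,y)Z(x,y)-\Phi_G(y)|\le e^{-Q^2}.\tag{6.2}$$

The family $G_\kappa$ is continuous in $\kappa$, and
$$\int_0^1\|G_\kappa-G_\kappa^0\|\,dy\le Q^9\|V-\chi\|_{L^1}+Q^{-400}\le Q^{-50}.$$
So Lemma 10 supplies two values of $\kappa$. The corresponding numbers $t^0,t^1$ satisfy
$$|t^0-t^1|\ge\hbar^2/\beta\ge Q'^{-3}\Lambda^{-1}.$$

Fix either value. Since $|G|_{\sigma/2}\le2Q^{10}$, equation (5.2) extends $\Psi$ holomorphically, with
$$|\Psi|_{\sigma/2}\le2Q^{13}e^{S/2},\qquad\|\psi(y)\|\le2Q^{12}\ \text{ for real }y\text{ with }|y-y_*|\le\hbar .\tag{6.3}$$
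Equation (5.2) also shows that $\Psi(y+s)(I+sN_+)$ solves $\partial_sY=G(y+s)Y$. Thus
$$\Psi(y+\hbar)^{-1}\Phi_G(y)\Psi(y)=I+\hbar N_+=D^{-1}PD .\tag{6.4}$$

### 6.3. The new frame

Define
$$B'(x)=B(x)\,D\,Z(x,mx)\,\Psi(mx)\,D^{-1}.$$
It is holomorphic on $|\operatorname{Im}x|<Q'^{-2}$, because $|m|Q'^{-2}\le\hbar<\sigma/2$.

**Proof of (P1).** We have $m(x+\alpha)\equiv mx+\hbar\pmod1$. So (6.2), (6.3) and (6.4) give
$$|B'(\cdot+\alpha)^{-1}M_{g'}B'-P|_{Q'^{-2}}\le4Q'Q^{26}e^{2Q}e^{-Q^2}.$$
For large $Q$ this is at most $Q'^{-3b}\Lambda'^{-1}$, since $Q'\le Q^b$ and $\Lambda'\le e^Q$.

**Proof of (P2).** Using $\|D\|^2=Q'$, we get
$$|B'|_{Q'^{-2}}^2\le16\,Q'^2Q^{29}\Lambda e^S=16\,Q^{29}Q'^{5/2}\Lambda'\le Q'^3\Lambda' .$$

**Proof of (4.1).** The first column of $B'$ is
$$B'(x)e_1=B(x)\operatorname{diag}(1,\hbar)\,Z(x,mx)\,\psi(mx).\tag{6.5}$$
At the points in (4.1), (6.3) gives $\|B'e_1\|^2\le16Q^{27}\Lambda\le Q'\Lambda$.

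**Proof of (P3).** By (6.5), (6.1) and (5.3), for real $x$,
$$|B_{11}'(x)-B_{11}(x)\psi_1(mx)|\le Q^{-400}(\Lambda e^S)^{1/2}.\tag{6.6}$$
In particular,
$$\sup_{\mathbb T}B_{11}'^2\le Q^{30}\Lambda e^S=Q^{30}Q'^{1/2}\Lambda'\le Q'\Lambda' .$$

For the lower bound, expand in Fourier series:
$$\int_{\mathbb T}B_{11}^2(x)\psi_1^2(mx)\,dx=\sum_{j\in\mathbb Z}\widehat{B_{11}^2}(-jm)\,\widehat{\psi_1^2}(j).$$
Every coefficient of $\psi_1^2$ is bounded by $\int\psi_1^2$. By (P2) and $|m|\ge Q^3$, we have $|\widehat{B_{11}^2}(jm)|\le Q^3\Lambda e^{-2\pi|j|Q}$. So the term $j=0$ dominates, and the integral is at least
$$\tfrac12\Lambda\int_0^1\psi_1^2\ge\tfrac12Q^{-6}\Lambda e^S .$$
With (6.6) this gives
$$\langle B_{11}'^2\rangle\ge Q^{-7}\Lambda e^S=Q^{-7}Q'^{1/2}\Lambda'\ge\Lambda' .$$
This proves Lemma 8. ∎

## 7. Appendix: the proof of Lemma 6

Put $\delta=\sigma/(4r)$ and $\sigma_j=\sigma-2j\delta$. For $0\le j\le r$ we construct $SL(2,\mathbb R)$-valued maps $\mathcal A_j=\Phi_{G_j}+R_j$ with
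$$\rho_j:=|R_j|_{\sigma_j}\le\theta^j\hbar\Gamma,\qquad|G_j|_{\sigma_j}\le\Gamma\sum_{i<j}\theta^i\le2\Gamma .$$
Start with $\mathcal A_0=\mathcal A$ and $G_0=0$. Given step $j$, put $K_j=\hbar^{-1}\langle R_j^\circ\rangle$, so that $|K_j|_{\sigma_j}\le\theta^j\Gamma$. By (2.1), solve
$$X_j(x+\alpha,y)-X_j(x,y)=R_j^\circ-\langle R_j^\circ\rangle,\qquad|X_j|_{\sigma_j-\delta}\le C\delta^{-\tau-1}\rho_j .$$
The matrix $X_j$ is traceless. Define
$$G_{j+1}=G_j+K_j,\qquad\mathcal A_{j+1}(x,y)=e^{-X_j(x+\alpha,y+\hbar)}\mathcal A_j(x,y)e^{X_j(x,y)}.$$

The following four estimates hold on the strips of width $\sigma_{j+1}$.

1. Since $\mathcal A_j=I+O(\hbar\Gamma)$, expanding the exponentials gives
$$\mathcal A_{j+1}=\mathcal A_j-X_j(x+\alpha,y+\hbar)+X_j(x,y)+O(\hbar\Gamma\delta^{-2\tau-2}\rho_j).$$
2. By Cauchy's estimate, $X_j(x+\alpha,y+\hbar)-X_j(x+\alpha,y)=O(\hbar\delta^{-\tau-2}\rho_j)$.
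3. Since $\det\mathcal A_j=\det\Phi_{G_j}=1$, we have $\operatorname{tr}(\Phi_{G_j}^{-1}R_j)=-\det R_j$. Hence $R_j-R_j^\circ=O(\hbar\Gamma\rho_j)$.
4. By Duhamel's formula and Cauchy's estimate,
$$\Phi_{G_{j+1}}-\Phi_{G_j}=\int_0^\hbar K_j(y+t)\,dt+O(\hbar\Gamma\rho_j)=\langle R_j^\circ\rangle+O\big(\hbar(\Gamma+\delta^{-1})\rho_j\big).$$

In $R_{j+1}=\mathcal A_{j+1}-\Phi_{G_{j+1}}$ the main terms cancel. So $\rho_{j+1}\le C\hbar\Gamma\delta^{-2\tau-2}\rho_j\le\theta\rho_j$ if $C_1$ is large enough. Enlarging $C_1$, we also have $|X_j|_{\sigma_{j+1}}\le\theta^{j+1}/4$.

Take $Z=e^{X_0}\cdots e^{X_{r-1}}$ and $G=G_r$. Since $K_0=\hbar^{-1}\langle\mathcal A^\circ\rangle$ and $\hbar\Gamma\le1$, the three stated bounds follow. Each of the finitely many steps is continuous in $\mathcal A$ and preserves reality. ∎

## References

[A1] A. Avila, *Global theory of one-frequency Schrödinger operators*, Acta Math. 215 (2015), 1–54.

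[A2] A. Avila, *KAM, Lyapunov exponents, and the Spectral Dichotomy for typical one-frequency Schrödinger operators*, arXiv:2307.11071.

[AJ] A. Avila, S. Jitomirskaya, *Almost localization and almost reducibility*, J. Eur. Math. Soc. 12 (2010).

[Be] P. Berger, *Generic family with robustly infinitely many sinks*, Invent. Math. 205 (2016).

[Bj] K. Bjerklöv, *Explicit examples of arbitrarily large analytic ergodic potentials with zero Lyapunov exponent*, Geom. Funct. Anal. 16 (2006).

[BD] C. Bonatti, L. Díaz, *Persistent nonhyperbolic transitive diffeomorphisms*, Ann. of Math. 143 (1996).

[Bo] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Princeton University Press, 2005.

[CCYZ] A. Cai, C. Chavaudret, J. You, Q. Zhou, *Sharp Hölder continuity of the Lyapunov exponent of finitely differentiable quasi-periodic cocycles*, Math. Z. 291 (2019); arXiv:1706.08649.

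[CGYZ] H. Cheng, L. Ge, J. You, Q. Zhou, *Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications*, Adv. Math. 409 (2022).

[CS] W. Craig, B. Simon, *Subharmonicity of the Lyaponov index*, Duke Math. J. 50 (1983).

[FK] A. Fedotov, F. Klopp, *On the singular spectrum for adiabatic quasi-periodic Schrödinger operators on the real line*, arXiv:math-ph/0304035.

[Ge] L. Ge, *On the almost reducibility conjecture*, arXiv:2306.16376.

[GWYZ] L. Ge, Y. Wang, J. You, X. Zhao, *Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schrödinger cocycles*, arXiv:2102.05175.

[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[HSY] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

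[LTY] J. Liang, K. Tao, J. You, *Discontinuity of Lyapunov exponent in spaces of quasiperiodic cocycles: Smoothness vs Arithmetic*, arXiv:2510.24041.

[N] A. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[WY] Y. Wang, J. You, *Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles*, Duke Math. J. 162 (2013).

[WZ] Y. Wang, Z. Zhang, *Uniform positivity and continuity of Lyapunov exponents for a class of $C^2$ quasiperiodic Schrödinger cocycles*, J. Funct. Anal. 268 (2015).

[XGW] J. Xu, L. Ge, Y. Wang, *The precise regularity of the Lyapunov exponent for $C^2$ Cos-type quasiperiodic Schrödinger cocycles with large couplings*, arXiv:2006.03381.

[XZ] J. Xu, S. Zhang, *Energy discontinuity of the Lyapunov exponent for quasiperiodic Schrödinger operators with Gevrey potentials*, arXiv:2610.32623.
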